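\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{summarytheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\nbhd}{\bar{\mathcal{N}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pc}{Pc}

\title{Quasiisometric rigidity for almost every right-angled Coxeter group}
\author{Claude}
\date{Autonomous unpublished manuscript}

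\begin{document}

\begin{abstract}
We give a condition on the Coxeter diagram $\Gamma$ of a right-angled Coxeter group $W$ under which every quasiisometry of $W$ is at bounded distance from a unique composition of a diagram automorphism and a left translation. Almost every diagram satisfies the condition. Two such groups are quasiisometric only if their diagrams are isomorphic. Every finitely generated group quasiisometric to $W$ is, modulo a finite normal subgroup, a finite index subgroup of $W\rtimes\Aut(\Gamma)$.

These are Coxeter counterparts of the quasiisometric rigidity of mapping class groups. We prove them by showing that quasiisometries respect certain product regions, which need not contain flats of maximal dimension, and that the walls of the Davis complex can be reconstructed from incidences between parabolic subgroups of ranks two and three.
\end{abstract}

\maketitle
\tableofcontents

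\section{Introduction}

Our subject is the classification of Coxeter groups up to quasiisometry. One would like to know how much of a Coxeter system $(W,S)$ is remembered by the coarse geometry of its Davis complex $\Sigma$, and which other groups share that geometry. These questions have been studied most in the right-angled case; see Dani's survey \cite{Dani}.

Cashen, Chu, and Tao \cite{CCT1} proposed studying Coxeter groups on the model of the mapping class group (MCG) of a surface, with parabolic subgroups in place of subsurfaces. They constructed an analogue of the curve graph, and later proved that $\Sigma$ is hierarchically hyperbolic \cite{CCT2}. For MCGs, a principal application of this kind of structure is rigidity. Behrstock, Kleiner, Minsky, and Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham} showed that, outside a few sporadic cases, every quasiisometry is close to translation by an extended mapping class. One first shows that a quasiisometry permutes the Dehn twist flats. It therefore acts on the curve graph, and Ivanov's theorem \cite{Iva} identifies the action.

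We show that the analogy extends to rigidity for almost every right-angled Coxeter group.

The Coxeter diagram $\Gamma$ of a right-angled system has vertex set $S$, with an edge between each pair of generators that do not commute. For $T\subset S$, let $T^\perp$ be the set of generators outside $T$ that commute with all of $T$. A \emph{connected triple} is a set of three vertices spanning a connected subgraph of $\Gamma$.

\begin{definition}\label{def:ample}
A right-angled Coxeter system is \emph{ample} if $\Gamma$ is connected, has at least four vertices, and for every connected triple $A$:
\begin{enumerate}
\item $A^\perp$ spans a connected subgraph with at least three vertices, and
\item $(A^\perp)^\perp=A$.
\end{enumerate}
\end{definition}

A \emph{standard map} $W\to W'$ is a map $x\mapsto g\,\alpha(x)$, where $g\in W'$ and $\alpha$ is induced by an isomorphism of Coxeter diagrams.

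\begin{summarytheorem}[Theorem~\ref{thm:main}]
If $(W,S)$ and $(W',S')$ are ample, then every quasiisometry $W\to W'$ is at bounded distance from a unique standard map. In particular, $W$ and $W'$ are quasiisometric if and only if their diagrams are isomorphic, and the quasiisometry group of $W$ is $W\rtimes\Aut(\Gamma)$.
\end{summarytheorem}

This determines all groups with the coarse geometry of $W$.

\begin{summarytheorem}[Corollary~\ref{cor:groups}]
If $(W,S)$ is ample, then every finitely generated group quasiisometric to $W$ has a homomorphism to $W\rtimes\Aut(\Gamma)$ with finite kernel and finite index image.
\end{summarytheorem}

Ampleness is the typical behavior, over a wide range of densities.

\begin{summarytheorem}[Theorem~\ref{thm:random} and Corollary~\ref{cor:count}]
Let each pair among $n$ generators commute with probability $p=p(n)$, independently. If $np^3(1-p)\geq 40\log n$, then the resulting right-angled system is ample with probability tending to $1$.

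Consequently, almost every right-angled Coxeter group is its own quasiisometry group, and the right-angled Coxeter groups of rank $n$ fall into $(1+o(1))\,2^{\binom n2}/n!$ quasiisometry classes.
\end{summarytheorem}

\subsection{Scope of the criterion}
Ampleness can be checked from the diagram in polynomial time, and it has small explicit examples.

\begin{example}
Let $\Gamma$ be a cycle of length $n\geq 8$. A connected triple $A$ consists of three consecutive vertices, $A^\perp$ is a path on $n-5$ vertices, and $(A^\perp)^\perp=A$. So the system is ample.
\end{example}

A large random diagram contains any given diagram as a full subgraph. Hence every right-angled Coxeter group is a special subgroup of an ample one.

The classification needs both systems to be ample, because $W$ has finite index subgroups that are right-angled Coxeter groups with larger diagrams. Corollary~\ref{cor:groups} describes what can happen otherwise. Our results do not cover Coxeter groups that are not right-angled, or random right-angled groups with $p$ much smaller than $n^{-1/3}$.

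\subsection{What replaces Dehn twist flats and Ivanov's theorem?}
Every curve on a surface contributes to a flat of maximal dimension in the MCG. A given Coxeter generator need not contribute to any such flat. We use two-dimensional flats instead, and two other properties make up for the missing dimensions.
\begin{itemize}
\item The flats are \emph{taut}: in an asymptotic cone, a disc spanning a loop in the flat must cover the inside of the loop.
\item They branch along all horizontal and all vertical lines.
\end{itemize}
Both properties are topological, so they pass to quasiisometric images. Tautness places the image in a square complex, and branching aligns it with the squares. Branching also excludes sublinear shears such as $(x,y)\mapsto(x,y+\sqrt{|x|})$, which cones cannot detect. The outcome, Theorem~\ref{thm:product}, is a restriction on quasiisometries between arbitrary right-angled Coxeter groups.

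In the ample case it follows that quasiisometries permute the irreducible parabolic subgroups of ranks two and three. The reflections themselves have finite order, so they are not directly visible to coarse geometry. We recover them as one recovers points from lines and planes in projective space, where three lines that are pairwise coplanar, but not all in one plane, are concurrent. This gives our analogue of Ivanov's theorem, Theorem~\ref{thm:ivanov}.

\subsection{Relation to earlier work}
Quasiisometric rigidity was known for Coxeter groups coming from special geometries. These include nonuniform hyperbolic lattices, by Schwartz \cite{Sch}, and lattices in Fuchsian buildings, by Bourdon and Pajot \cite{BP} and Xie \cite{Xie}. Bounds and Xie \cite{BX} used the latter to classify the right-angled groups defined by generalized polygons. Dani and Thomas \cite{DT} classified a family of hyperbolic examples using JSJ trees.

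Random right-angled Coxeter groups were studied by Charney and Farber \cite{CF}. Divergence can be computed from the diagram, by Levcovitz \cite{Lev}, but it is quadratic for almost every diagram \cite{BFHS}. Fioravanti, Levcovitz, and Sageev \cite{FLS} proved uniqueness of cubical coarse medians for many right-angled Coxeter groups. We know of no earlier rigidity or classification theorem for quasiisometries that applies to almost every diagram.

The closest classification results concern right-angled Artin groups, and are due to Bestvina, Kleiner, and Sageev \cite{BKS} and Huang \cite{HuaRAAG}. Those groups have very large quasiisometry groups, so the analogue of Theorem~\ref{thm:main} fails for them. We borrow from \cite{HuaRAAG} the idea of recognizing separation by deleting stars in a commutation graph. Fioravanti \cite{Fio} proved an Ivanov theorem for contact graphs of cube complexes. The passage from automorphisms of $\Sigma$ to standard maps is the star rigidity argument of Haglund and Paulin \cite{HP}.

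Our treatment of flats has several sources. The use of local homology in asymptotic cones, and the descent through scales in Lemma~\ref{lem:attract}, go back to Kleiner and Leeb \cite{KL} and Kapovich, Kleiner, and Leeb \cite{KKL}. Quasiflats of maximal dimension were described by Huang \cite{HuaFlats} for cube complexes and by Behrstock, Hagen, and Sisto \cite{BHS} for hierarchically hyperbolic spaces. Tautness is a version of the full support property of the Morse quasiflats of Huang, Kleiner, and Stadler \cite{HKS1,HKS2}, who showed that such properties can substitute for maximal dimension. Bowditch \cite{Bow18} used finite median subalgebras to straighten products of branching trees of maximal rank. Proposition~\ref{prop:split} follows his method, with tautness replacing the rank hypothesis. We prove all the statements about flats that we use.

\subsection{Outline}
Section~\ref{sec:prelim} collects facts about walls, parabolic subgroups, and asymptotic cones. Section~\ref{sec:products} proves the theorem on product regions and does not use ampleness. Section~\ref{sec:walls} proves the analogue of Ivanov's theorem and is purely combinatorial. Section~\ref{sec:rigidity} combines the two and treats random diagrams. Table~\ref{tab} lists the correspondences with the MCG argument.

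\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l}
\hline
\textbf{Mapping class group} & \textbf{Ample Coxeter system}\\
\hline
Curve, with its Dehn twist & Infinite dihedral parabolic subgroup\\
Connected subsurface & Irreducible parabolic subgroup\\
Disjointness & $Q\leq P^\perp$\\
Dehn twist flat & Full flat\\
Ivanov's theorem & Theorem~\ref{thm:ivanov}\\
Extended mapping class group & $W\rtimes\Aut(\Gamma)$\\
\hline
\end{tabular}
\medskip
\caption{Ingredients of the two rigidity proofs}\label{tab}
\end{table}

\section{Preliminaries}\label{sec:prelim}

All Coxeter systems are right-angled and of finite rank. Two generators are \emph{neighbors} if they are adjacent in $\Gamma$, that is, if they do not commute. Let $N(s)$ be the set of neighbors of $s$, and write $s^\perp$ for $\{s\}^\perp$. Thus $S=\{s\}\sqcup N(s)\sqcup s^\perp$. A subset of $S$ is \emph{irreducible} if it spans a connected subgraph.

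The unproved facts in the next two subsections are standard; see \cite{Davis}, \cite{Sag}, \cite{AM}, and \cite[Section~2]{CCT1}.

\subsection{Walls}
The Davis complex $\Sigma$ is a CAT(0) cube complex whose $1$-skeleton is the Cayley graph of $(W,S)$. We use its $\ell^1$ path metric $d$. The distance between two vertices is the number of walls separating them. We write $\nbhd_r$ for closed neighborhoods.

We identify a wall with the reflection that fixes it. All edges dual to a wall have the same label, the \emph{type} of the wall. The two \emph{halfspaces} $M^\pm$ of a wall $M$ are the convex subcomplexes spanned by the vertices on its two sides. Two walls \emph{cross} if all four intersections of their halfspaces are nonempty. Their types are then distinct and commute.

The distance from a vertex to a convex subcomplex is the number of walls separating them. A shortest edge path between two convex subcomplexes crosses exactly the walls separating them. A \emph{chain} is a sequence of pairwise disjoint walls, each separating its predecessor from its successor.

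\subsection{Parabolic subgroups and subcomplexes}
A \emph{parabolic subgroup} is a conjugate $P=xW_Tx^{-1}$ of a special subgroup. It determines its \emph{type} $T$ and its \emph{rank} $|T|$, and it is \emph{irreducible} if $T$ is. It is the stabilizer of the convex \emph{parabolic subcomplex} $x\Sigma_T$, and a wall cuts this subcomplex exactly when it belongs to $P$.

Intersections of parabolics are parabolic, so every subset of $W$ has a \emph{parabolic closure} $\pc$. A proper inclusion of parabolics increases rank. If $P\leq Q$, then each parabolic subcomplex with stabilizer $Q$ contains one with stabilizer $P$.

For $P=xW_Tx^{-1}$ define
\[P^\perp:=xW_{T^\perp}x^{-1},\qquad R_P:=x\Sigma_{T\sqcup T^\perp}\cong\Sigma_T\times\Sigma_{T^\perp}.\]
The walls of $P^\perp$ are those that cross every wall of $P$. Hence $\perp$ reverses inclusions, and $Q\leq P^\perp$ if and only if $P\leq Q^\perp$. The normalizer of $P$ is $P\times P^\perp$. The \emph{product region} $R_P$ therefore depends only on $P$, and it contains every parabolic subcomplex with stabilizer $P$. When $P$ is generated by a single wall, $R_P$ is the \emph{carrier} of that wall.

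Let $\cP_2$ and $\cP_3$ be the sets of irreducible parabolics of ranks $2$ and $3$. Members of $\cP_2$ are infinite dihedral, and each is the parabolic closure of any two of its walls. So distinct members of $\cP_2$ share at most one wall. Members of $\cP_3$ are isomorphic to $\Z_2*\Z_2*\Z_2$ or $\Z_2^2*\Z_2$, so they have exponential growth. A parabolic containing no member of $\cP_3$ is virtually Abelian.

\begin{lemma}\label{lem:closure}
If every wall of a set $\cA$ crosses every wall of a set $\cB$, then $\pc(\cB)\leq\pc(\cA)^\perp$.
\end{lemma}
\begin{proof}
For $M\in\cA$, the parabolic $\langle M\rangle^\perp$ contains $\cB$, so it contains $\pc(\cB)$. Thus $\cA\subset\pc(\cB)^\perp$, and so $\pc(\cA)\leq\pc(\cB)^\perp$.
\end{proof}

Say that a set $Z\subset W$ is \emph{carried} by a parabolic $P$ if there is a uniform bound on the number of walls outside $P$ that separate two points of $Z$.

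\begin{lemma}\label{lem:carry}
Let $P$ and $Q$ be parabolics, and let $\Upsilon$ be any parabolic subcomplex with stabilizer $P$.
\begin{enumerate}
\item $Z$ is carried by $P$ if and only if $Z$ lies in a finite neighborhood of $\Upsilon$.
\item If $Z$ is carried by $P$ and by $Q$, then it is carried by $P\cap Q$.
\item If $P$ is irreducible and infinite and $\Upsilon$ is carried by $Q$, then $P\leq Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
A wall outside $P$ that separates two points separates one of them from $\Upsilon$. Conversely, fix $z_0\in Z$. A wall separating $z\in Z$ from $\Upsilon$ is outside $P$, and it separates $z_0$ either from $z$ or from $\Upsilon$. This proves (1). Item (2) is immediate.

For (3), let $M$ be a wall of $P$, of type $s$, and let $t$ be a neighbor of $s$ in the type of $P$. The line labelled $\cdots stst\cdots$ through an edge of $\Upsilon$ dual to $M$ goes arbitrarily far from $M$ on both sides. By (1), $M$ cuts each parabolic subcomplex with stabilizer $Q$.
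\end{proof}

\subsection{Asymptotic cones}\label{sec:cones}
Fix a nonprincipal ultrafilter $\omega$. An asymptotic cone $X$ of a Davis complex is a complete geodesic median metric space. Write $m$ for its median and
\[I(x,y):=\{z\mid d(x,z)+d(z,y)=d(x,y)\}.\]
A subset is \emph{convex} if it contains $I(x,y)$ whenever it contains $x$ and $y$.

Let $\kappa$ be the square root of the dimension of the Davis complex. Comparison with the CAT(0) metric shows that $X$ is simply connected, and that two loops at pointwise distance at most $\delta$ are homotopic within the closed $\kappa\delta$-neighborhood of the first. A nonempty ultralimit $C_\omega$ of convex subcomplexes is closed and convex. The limit of the closest point projections is a $1$-Lipschitz retraction $X\to C_\omega$ that moves each point $z$ by exactly $d(z,C_\omega)$.

A \emph{box complex} in $X$ is an isometrically embedded copy of a finite CAT(0) cube complex in which each wall $i$ has been given a width $w_i>0$. Its points have coordinates $t_i\in[0,w_i]$, and its metric is $\sum_i|t_i-t_i'|$. The next lemma is due to Bowditch \cite{Bow16}. We include the short proof.

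\begin{lemma}\label{lem:box}
Every finite subset of $X$ lies in the vertex set of a box complex, whose cubes can be taken arbitrarily small.
\end{lemma}
\begin{proof}
The subset generates a finite median subalgebra $\Pi$, which is the vertex set of a finite CAT(0) cube complex $\Xi$. By Chatterji, Dru\c{t}u, and Haglund \cite{CDH}, the partitions of $X$ into two convex sets carry a measure for which the distance between two points is the measure of the set of partitions separating them. Let $\cW_i$ be the set of partitions that induce the wall $i$ on $\Pi$. These sets are disjoint. Let $w_i$ be the measure of $\cW_i$, and choose a geodesic $\sigma_i\colon[0,w_i]\to X$ between the ends of an edge dual to $i$.

Send a point of $\Xi$ with coordinates $(t_i)$ to the point of $X$ that is on the same side as $\sigma_i(t_i)$ of each partition in $\cW_i$, and on the same side as $\Pi$ of every other partition. To see that this point exists, take a cube containing $(t_i)$. Let $v$ be a vertex of the cube, $v^*$ the opposite vertex, and $v_i$ the vertex adjacent to $v$ across $i$. Combine the points $m(v,v_i,\sigma_i(t_i))$ using the operation $z\vee z':=m(z,z',v^*)$. The resulting map is an isometric embedding. Finally, subdivide.
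\end{proof}

\section{Quasiisometries and product regions}\label{sec:products}

In this section $(W,S)$ and $(W',S')$ are arbitrary right-angled systems, with Davis complexes $\Sigma$ and $\Sigma'$. We extend maps on $W$ to $\Sigma$ by choosing nearest vertices. Section~\ref{sec:taut} constructs flats and shows that their images are taut. Section~\ref{sec:split} uses branching to show that these images are products in every cone. Section~\ref{sec:return} returns from the cones to prove the following.

\begin{theorem}[Product theorem]\label{thm:product}
Let $A,B\subset S$ be irreducible sets with at least three elements each, such that $B\subset A^\perp$ and $(A\cup B)^\perp=\emptyset$. For all $\lambda$ and $\epsilon$ there exists $D$ with the following property.

For every $(\lambda,\epsilon)$-quasiisometry $f\colon W\to W'$ and every parabolic subcomplex $\Upsilon=x\Sigma_{A\cup B}\cong\Sigma_A\times\Sigma_B$, there are parabolics $P'$ and $Q'\leq P'^\perp$ of $W'$ such that:
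\begin{enumerate}
\item Each set $f(\Sigma_A\times\{y\})$ is carried by $P'$, and each set $f(\{y\}\times\Sigma_B)$ is carried by $Q'$.
\item $f(\Upsilon)\subset\nbhd_D(R_{P'})$.
\end{enumerate}
\end{theorem}

Fix $A$, $B$, $\lambda$, and $\epsilon$ for the rest of the section.

\subsection{Full flats and taut planes}\label{sec:taut}
Some $c\in A$ has two distinct neighbors $a,b\in A$. Walk in $\Gamma$ from $c$ through all of $A$, staying in $A$, and then retrace the walk. This gives a palindrome $w_A$ that begins and ends with $c$, uses every letter of $A$, and has no two consecutive letters that commute.

An \emph{$A$-line} is a biinfinite edge path in $\Sigma_A$ labelled
\[\cdots w_A\,u_{-1}\,w_A\,u_0\,w_A\,u_1\,w_A\cdots,\qquad u_i\in\{a,b,ab,ba\}.\]
The reverse of an $A$-line is an $A$-line. An \emph{$A$-ray} is a subray of an $A$-line. A \emph{tripod} consists of three rays from one vertex, any two of which form an $A$-line. Make the same definitions for $B$. A \emph{full flat} is the product of an $A$-line and a $B$-line in a subcomplex $x\Sigma_{A\cup B}$.

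\begin{lemma}\label{lem:lines}
Every $A$-line is a geodesic, and the walls dual to the letters in its copies of $w_A$ form a chain. Every vertex of $\Sigma_A$ is the center of a tripod. Along any $A$-line, the vertices at which a third ray can be attached to form a tripod occur with uniformly bounded gaps.
\end{lemma}
\begin{proof}
The only commutation moves available in the label interchange $ab$ and $ba$ inside some $u_i$. These never produce two equal consecutive letters, so the word is reduced. Two walls dual to a geodesic cross only if commutation moves can reverse their order, which gives the chain.

Three rays from one vertex form a tripod if their labels begin with $aw_A$, $bw_A$, and $w_A$, respectively, and continue in the permitted pattern. An $A$-line supplies two such rays at the initial vertex of each $u_i$ of length one, and at the middle vertex of each $u_i$ of length two.
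\end{proof}

Let $f_n$ be $(\lambda,\epsilon)$-quasiisometries, let $F_n\colon(\R^2,\ell^1)\to\Sigma$ be full flats with their product parameterizations, and let $\tau_n\to\infty$. Let $X$ be the cone of $\Sigma'$ with scales $\tau_n$ and basepoints within $O(\tau_n)$ of $f_nF_n(0)$. The maps $z\mapsto f_nF_n(\tau_nz)$ have as their ultralimit a $\lambda$-biLipschitz embedding $\phi\colon\R^2\to X$, which we call a \emph{limit plane}. A \emph{rectangle} in $\R^2$ means a product of two compact intervals.

\begin{lemma}[Tautness]\label{lem:taut}
Let $\phi$ be a limit plane and $\Delta$ a rectangle. If $u\colon\Delta\to X$ is continuous and agrees with $\phi$ on $\partial\Delta$, then $\phi(\Delta)\subset u(\Delta)$.
\end{lemma}
\begin{proof}
Let $F=\gamma\times\gamma'$ be a full flat, and let $\cV$ and $\cV'$ be the chains given by Lemma~\ref{lem:lines}, regarded as walls of $\Sigma$. For a vertex $z$ of $\Sigma$, let $r(z)$ be the vertex of $F$, earliest in both coordinates, that is on the same side as $z$ of every wall of $\cV\cup\cV'$. The map $r$ is $3$-Lipschitz and moves vertices of $F$ by at most $4$.

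Suppose $z$ and $z'$ are separated by at least $2|w_A|$ walls of $\cV$ and at least $2|w_B|$ walls of $\cV'$. Every type in $A\cup B$ occurs among these walls, and each of them separates $\{z,r(z)\}$ from $\{z',r(z')\}$. A wall separating $\{z,z'\}$ from $\{r(z),r(z')\}$ would cross all of them, so its type would lie in $(A\cup B)^\perp=\emptyset$. Hence each wall separating $z$ from $r(z)$ separates $z$ from $z'$ or $r(z)$ from $r(z')$. This gives
\begin{equation}\label{eq:rankone}
d(z,r(z))\leq 4\,d(z,z').
\end{equation}

Now let $Y$ be the cone of $\Sigma$ corresponding to $X$, and let $E\cong\R^2$ be the limit of the flats $F_n$. The $f_n$ induce a homeomorphism $Y\to X$, so it suffices to prove the lemma for the inclusion $E\subset Y$. The maps $r$ induce a continuous retraction $r\colon Y\to E$, and \eqref{eq:rankone} holds whenever $r(z)$ and $r(z')$ differ in both coordinates.

Suppose $d(z_0,E)=\delta>0$. Then \eqref{eq:rankone} fails for all $z,z'$ in the ball of radius $\delta/10$ about $z_0$. Any two points in the $r$-image of that ball therefore share a coordinate, so the image lies in one horizontal or vertical line.

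Let $u\colon\Delta\to Y$ restrict to the inclusion on $\partial\Delta$. The image of $r\circ u$ contains $\Delta$. By the previous paragraph and second countability of $\Delta$, the set $r(u(\Delta)\smallsetminus E)$ lies in countably many lines. Thus $u(\Delta)\cap E$ contains a dense subset of $\Delta$. It is compact, so it contains $\Delta$.
\end{proof}

Tautness turns sublinear closeness to a convex set into uniform closeness.

\begin{lemma}\label{lem:attract}
There is a constant $D$ with the following property. Let $f$ be a $(\lambda,\epsilon)$-quasiisometry, $F$ a full flat, and $C\subset\Sigma'$ a convex subcomplex. Suppose that, in some cone with constant basepoint, the limit plane of $f\circ F$ lies in $C_\omega$. Then $f(F)\subset\nbhd_D(C)$.
\end{lemma}
\begin{proof}
Let $\eta:=1/(4\kappa\lambda)$. For $p\in F$, let $\delta(\tau)$ be the supremum of $d(f(z),C)$ over $z$ in the square $p+[-\tau,\tau]^2$ of $F$. We claim that there is $\tau_0$, independent of $f$, $F$, $C$, and $p$, such that
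\[\tau\geq\tau_0\ \text{ and }\ \delta(\tau)\leq\eta\tau\quad\Longrightarrow\quad\delta(\tau/2)\leq\eta\tau/2.\]

If not, a sequence of counterexamples gives a limit plane $\phi$ and a limit $C_\omega$ of convex subcomplexes such that $\phi([-1,1]^2)\subset\nbhd_\eta(C_\omega)$, but some point $z\in\phi([-\frac12,\frac12]^2)$ is not in $C_\omega$. Homotope the loop $\phi(\partial[-1,1]^2)$ to its retraction into $C_\omega$, staying within $\kappa\eta=1/(4\lambda)$ of the loop, and then contract it inside $C_\omega$. The point $z$ is at distance at least $1/(2\lambda)$ from the loop, so this disc misses $z$. That contradicts Lemma~\ref{lem:taut}.

For each $p$, the hypothesis gives $\delta(\tau)\leq\eta\tau$ for some arbitrarily large $\tau$. Halving repeatedly yields $d(f(p),C)\leq\eta\tau_0=:D$.
\end{proof}

\subsection{Limit planes are products}\label{sec:split}

\begin{proposition}\label{prop:split}
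Let $\phi$ be a limit plane. If each coordinate of $z\in\R^2$ lies weakly between the corresponding coordinates of $z'$ and $z''$, then $\phi(z)\in I(\phi(z'),\phi(z''))$.
\end{proposition}
\begin{proof}
\emph{Step 1. Given finitely many limit planes in $X$ and $T>0$, the images of $[-T,T]^2$ all lie in the $2$-skeleton of one box complex.}

For each plane, choose a finite $\delta$-dense set on the boundary of $[-T-1,T+1]^2$. Let $\Xi$ be a box complex having the images of all these points among its vertices. Join consecutive points by geodesic edge paths in $\Xi$. For small $\delta$, the boundary loop of each plane is homotopic to the resulting edge loop through an annulus that misses the image of $[-T,T]^2$. The edge loop contracts in $\Xi^{(2)}$. Now apply Lemma~\ref{lem:taut}.

\smallskip
\emph{Step 2. The plane is tiled by squares.}

Fix $T$. Choose a box complex $\Xi$, with cubes of diameter less than $1/\lambda$, such that $Z:=\phi([-T-2,T+2]^2)\subset\Xi^{(2)}$. Let $e$ be an open square of $\Xi$ whose closure meets $\phi([-T-1,T+1]^2)$. Then $e$ misses the boundary of $Z$. So $e\cap Z$ is closed in $e$ by compactness and open in $e$ by invariance of domain. Hence $e$ is contained in $Z$ or is disjoint from it.

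No open subset of $\R^2$ embeds in $\Xi^{(1)}$. Therefore $\phi([-T-1,T+1]^2)$ is covered by closed squares of $\Xi$ that are contained in $Z$. Call their $\phi$-preimages \emph{tiles}.

\smallskip
\emph{Step 3. Each tile is a rectangle on which $\phi$ is a product map.}

Let $e\subset Z$ be an open square of $\Xi$, let $p\in e$, and let $\ell$ be the image of the horizontal line through $\phi^{-1}(p)$. By Lemma~\ref{lem:lines}, there is a second limit plane in $X$ that shares a half-plane bounded by $\ell$ with $\phi$, and such that the union of the two planes is homeomorphic to the product of a line and a tripod. By Step~1, a neighborhood of $p$ in this union lies in the $2$-skeleton of another box complex $\Xi_1$. The union is not planar near any point of $\ell$, so near $p$ the line $\ell$ lies in $\Xi_1^{(1)}$. Each half of $\ell$ therefore leaves $p$ along an edge of $\Xi_1$.

Let $p'\in\ell$ be close to $p$. Then $I(p,p')\cap\Xi_1$ is a segment of an edge. Suppose $p$ and $p'$ differ in both coordinates of $e$. The other two corners of the rectangle they span in $e$ lie in $I(p,p')$. They also lie in $\Xi_1$, being points of $Z$ close to $p$. These two corners cannot lie on one geodesic from $p$ to $p'$, which is a contradiction. So each half of $\ell$ leaves $p$ along one of the four axis directions of $e$.

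The same holds for the vertical line through $p$. The four half-lines thus occupy the four axis directions, and their cyclic order shows that opposite half-lines occupy opposite directions. Since $p$ was arbitrary, each segment of $e$ parallel to a side is the image of a horizontal or a vertical segment, and two such segments that cross are of different kinds. The claim follows.

\smallskip
\emph{Step 4. Distinct rows and columns have distinct walls.}

The tiles are cells of a complex, so they meet side to side. Being rectangles, those that meet $(-T,T)^2$ form a grid. The horizontal edges in one column are all dual to one wall of $\Xi$, and so are the vertical edges in one row. Each column wall crosses each row wall.

Suppose two consecutive horizontal edges span a square of $\Xi$. Together with a vertical edge at their common vertex they then span a $3$-cube. Two adjacent tiles map onto two faces of that cube. The other four faces form a disc with the same boundary that misses the interiors of those two faces. This contradicts Lemma~\ref{lem:taut}.

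So each horizontal grid line maps to an embedded edge path in which no two consecutive edges span a square. Such a path in a CAT(0) cube complex is a geodesic, so the column walls are distinct. The row walls are distinct for the same reason.

It follows that on $[-T,T]^2$ each coordinate $t_i\circ\phi$ is a monotone function of just one of the two variables. The metric on $\Xi$ is $\sum_i|t_i-t_i'|$, so the proposition holds on $[-T,T]^2$. Finally, $T$ was arbitrary.
\end{proof}

\subsection{Returning from the cone}\label{sec:return}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $D$ be as in Lemma~\ref{lem:attract}. Fix $f$, $\Upsilon$, and one cone $X$ of $\Sigma'$ with constant basepoint $o$. Each $A$-ray $\rho$ gives a limit ray in $X$ starting at $o$, namely the limit of $f(\rho\times\{y\})$. It does not depend on $y$, and we again call it an $A$-ray. The same applies to $B$. An $A$-ray and a $B$-ray bound a quadrant $\phi([0,\infty)^2)$ of a limit plane.

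Let $M$ be a wall of $\Sigma'$. The convex sets $M^+_\omega$ and $M^-_\omega$ cover $X$, and both contain $o$. Proposition~\ref{prop:split} gives three facts about each quadrant.
\begin{enumerate}[label=(\roman*)]
\item If $M^\pm_\omega$ contains $\phi(s,t)$, then it contains $\phi([0,s]\times[0,t])$.
\item If $M^\pm_\omega$ contains both bounding rays, then it contains the quadrant.
\item At least one of $M^+_\omega$ and $M^-_\omega$ contains the quadrant.
\end{enumerate}
For (iii), one of the two contains $\phi(t,t)$ for arbitrarily large $t$, and (i) applies.

Let $\cA$ be the set of walls $M$ such that each of $M^+_\omega$ and $M^-_\omega$ fails to contain some $A$-ray. Define $\cB$ using $B$-rays.

\smallskip
\emph{Every $M\in\cA$ crosses every $H\in\cB$.} Choose any two signs $\mu$ and $\nu$. There are an $A$-ray not contained in $M^{-\mu}_\omega$ and a $B$-ray not contained in $H^{-\nu}_\omega$. By (i), their quadrant has a point in neither of these sets. So $M^\mu\cap H^\nu\neq\emptyset$.

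\smallskip
\emph{If $M\notin\cA$ and $y$ is a vertex of $\Sigma_B$, then $f(\Sigma_A\times\{y\})$ lies in the closed $D$-neighborhood of one halfspace of $M$.} We may assume that $M^+_\omega$ contains every $A$-ray.

Suppose first that some $A$-ray is not contained in $M^-_\omega$. Applying (iii) to the quadrants it bounds shows that every $B$-ray lies in $M^+_\omega$. By (ii), $M^+_\omega$ contains the limit plane of every full flat in $\Upsilon$. These flats cover the vertices of $\Upsilon$, so Lemma~\ref{lem:attract} gives the claim.

Otherwise both limit halfspaces contain every $A$-ray. Take a tripod in $\Sigma_B$ centered at $y$. By (iii), two of its rays have limits in the same $M^\mu_\omega$. They form a $B$-line $\gamma'$ through $y$. By (ii), the limit plane of $\gamma\times\gamma'$ lies in $M^\mu_\omega$ for \emph{every} $A$-line $\gamma$. The $A$-lines cover the vertices of $\Sigma_A$, so Lemma~\ref{lem:attract} again gives the claim.

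\smallskip
Set $P':=\pc(\cA)$ and $Q':=\pc(\cB)$. Lemma~\ref{lem:closure} gives $Q'\leq P'^\perp$. By the last claim, a wall outside $\cA$ that separates two points of $f(\Sigma_A\times\{y\})$ passes within distance $D$ of one of them. The number of such walls is bounded in terms of $D$ and $|S'|$. This and the symmetric statement prove (1), with a bound independent of $y$.

Any two vertices of $\Upsilon$ are joined by one move in each factor. So $f(\Upsilon)$ is carried by $P'\times P'^\perp$, and lies in a finite neighborhood of $R_{P'}$. Applying Lemma~\ref{lem:attract} with $C=R_{P'}$ to each full flat in $\Upsilon$ proves (2).
\end{proof}

\section{Reconstructing the Davis complex}\label{sec:walls}

A standard map $x\mapsto g\,\alpha(x)$ extends to an isomorphism of Davis complexes. It induces the map $P\mapsto g\,\alpha(P)g^{-1}$ on parabolics. Primes on $\cP_2$ and $\cP_3$ refer to $W'$.

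\begin{theorem}\label{thm:ivanov}
Let $(W,S)$ and $(W',S')$ be ample. Let $\theta$ consist of bijections $\cP_2\to\cP_2'$ and $\cP_3\to\cP_3'$ such that, for all $L\in\cP_2$ and $P\in\cP_3$,
\[L\leq P\iff\theta L\leq\theta P\qquad\text{and}\qquad L\leq P^\perp\iff\theta L\leq(\theta P)^\perp.\]
Then $\theta$ is induced by a unique standard map.
\end{theorem}

Section~\ref{sec:ample} lists consequences of ampleness. Section~\ref{sec:triangles} recovers the walls and their crossings from $\theta$. Section~\ref{sec:halfspaces} recovers the halfspaces and proves the theorem.

\subsection{Ample diagrams}\label{sec:ample}

\begin{lemma}\label{lem:ample}
Let $(W,S)$ be ample and let $s\in S$.
\begin{enumerate}[label=(\alph*)]
\item If $t\in N(s)$, then $\{s,t\}$ lies in at least two connected triples.
\item If $u\in s^\perp$, then $s$ lies in a connected triple $A$ with $u\in A^\perp$. In particular, some neighbor of $s$ commutes with $u$.
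\item If $t\in N(s)$, then $t$ has a neighbor in $s^\perp$.
\item $|N(s)|\geq2$, and any two elements of $N(s)$ commute with each other or with a third element of $N(s)$.
\item There is a connected triple $A$ with $s\notin A\cup A^\perp$.
\item An automorphism of $\Gamma$ fixing $\{s\}\cup s^\perp$ pointwise is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be a connected triple and let $v\notin A=(A^\perp)^\perp$. Either $v$ has a neighbor in $A^\perp$, or $v\in A^\perp$. In the second case connectivity of $A^\perp$ provides such a neighbor too. Thus:
\begin{equation}\label{eq:dagger}
\text{Every vertex outside $A$ has a neighbor in $A^\perp$.}\tag{$\dagger$}
\end{equation}

We claim that, for each vertex $v$, every component $C$ of $\Gamma\smallsetminus v$ has at least three vertices. If $C=\{c\}$, take a connected triple $A$ containing $v$ but not $c$. If $C=\{c,c'\}$ with $c'\in N(v)$, take $A=\{c',v,v'\}$, where $v'\notin C$ is a neighbor of $v$. These choices are possible because $\Gamma$ is connected and has at least four vertices. In both cases $c\notin A$ and all neighbors of $c$ lie in $A$, contradicting \eqref{eq:dagger}. Hence:
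\begin{equation}\label{eq:ddagger}
\text{A vertex or edge of $\Gamma\smallsetminus v$ lies in a connected triple that omits $v$.}\tag{$\ddagger$}
\end{equation}

For (a), take one triple $\{s,t,v\}$ and apply \eqref{eq:ddagger} to $v$.

For (b), take a triple $A_0$ containing $u$ and omitting $s$. By \eqref{eq:dagger}, the set $A_0^\perp\cup\{s\}\subset u^\perp$ is connected. It has at least three vertices, so it contains the required triple.

For (c), apply \eqref{eq:dagger} to $t$ and a triple containing $s$ and omitting $t$.

For (d), if $N(s)=\{t\}$ then $\{s\}$ is a component of $\Gamma\smallsetminus t$, which is impossible. If $t,t'\in N(s)$ do not commute, apply \e{eq:dagger} to $s$ and a triple containing $t$ and $t'$ and omitting $s$.

For (e), take a triple that contains a neighbor of $s$ and omits $s$.

For (f), if $s\in A$ then $A^\perp\subset s^\perp$ is fixed pointwise, so $A=(A^\perp)^\perp$ is preserved. By (a), each set $\{s,t\}$ with $t\in N(s)$ is preserved, so $t$ is fixed.
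\end{proof}

\subsection{Recognizing walls}\label{sec:triangles}
A \emph{triangle} consists of distinct $L_1,L_2,L_3\in\cP_2$ for which there are distinct $P_{12},P_{13},P_{23}\in\cP_3$ with $L_i,L_j\leq P_{ij}$. The map $\theta$ preserves triangles. The next lemma holds in every right-angled system.

\begin{lemma}\label{lem:triangle}
The three members of a triangle have a common wall.
\end{lemma}
\begin{proof}
Comparing ranks gives $P_{12}\cap P_{13}=L_1$ and $P_{12}\cap P_{23}=L_2$. Let $E_i$ be the type of $L_i$, and let $T_{ij}$ be the type of $P_{ij}$. Choose parabolic subcomplexes $\Upsilon_{ij}$ with stabilizers $P_{ij}$. Choose $\ell_1,\ell_2\subset\Upsilon_{12}$ with stabilizers $L_1$ and $L_2$.

We first show that $L_1$ and $L_2$ share a wall. If $\ell_1$ and $\ell_2$ share a vertex this is clear, because the two-element subsets $E_1$ and $E_2$ of $T_{12}$ intersect. Otherwise let $\sigma$ be a shortest edge path from $\ell_1$ to $\ell_2$, and let $H$ be any wall that it crosses, of type $h\in T_{12}$.

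The wall $H$ separates $\ell_1$ from $\ell_2$. It belongs to $P_{12}$ but not to $L_1$ or $L_2$, so it belongs to neither $P_{13}$ nor $P_{23}$. Since $T_{12}$ is irreducible, $H$ belongs to neither $L_1^\perp$ nor $L_2^\perp$. Consecutive terms of the sequence
\[\ell_1,\quad R_{L_1},\quad\Upsilon_{13},\quad R_{L_3},\quad\Upsilon_{23},\quad R_{L_2},\quad\ell_2\]
intersect, so $H$ cuts one of them. The only possibility left is that $H$ cuts $R_{L_3}$ and belongs to $L_3^\perp$. Thus $h\in E_3^\perp$.

Both $E_1$ and $E_3$ lie in $T_{13}$, so we can fix $a\in E_1\cap E_3$. Likewise fix $a'\in E_2\cap E_3$. Then $a,a'\in T_{12}\cap h^\perp$. In a connected triple each vertex commutes with at most one other. So $a=a'$, and $h$ is the unique element of $T_{12}\cap a^\perp$. All edges of $\sigma$ therefore have label $h$, so $\sigma$ is a single edge from some $x$ to $xh$. The reflection $xax^{-1}=(xh)a(xh)^{-1}$ belongs to both $L_1$ and $L_2$.

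By symmetry, each pair $L_i,L_j$ shares a wall $M_{ij}$. If $M_{12}\neq M_{13}$, then $L_1=\pc(M_{12},M_{13})\leq P_{23}$, and so $P_{12}=\pc(L_1,L_2)=P_{23}$. This is a contradiction, so $M_{12}=M_{13}$ is common to all three.
\end{proof}

\begin{proposition}\label{prop:walls}
In the setting of Theorem~\ref{thm:ivanov}, there is a bijection $M\mapsto\theta M$ from the walls of $\Sigma$ to those of $\Sigma'$ such that $M\in L$ if and only if $\theta M\in\theta L$, for all $L\in\cP_2$. Two walls cross if and only if their images do.
\end{proposition}
\begin{proof}
Let $M$ be a wall of type $s$. The members of $\cP_2$ containing $M$ are the groups
\[L(y,t):=yW_{\{s,t\}}y^{-1},\]
where $y$ is a vertex of the carrier of $M$ and $t\in N(s)$. We have $L(ys,t)=L(y,t)$. For $u\in s^\perp$, we have $L(yu,t)=L(y,t)$ exactly when $u$ commutes with $t$. There are two kinds of triangles among these groups.
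\begin{enumerate}[label=(T\arabic*)]
\item $L(y,t)$, $L(y,t')$, $L(y,t'')$, for distinct $t,t',t''\in N(s)$.
\item $L(y,t)=L(yu,t)$, $L(y,t')$, $L(yu,t')$, where $u\in s^\perp$ commutes with $t$ but not with $t'$.
\end{enumerate}
In (T2), the three members of $\cP_3$ are the $y$- and $yu$-conjugates of $W_{\{s,t,t'\}}$ and the $y$-conjugate of $W_{\{s,u,t'\}}$. The first two are distinct because $u$ does not normalize $W_{\{s,t,t'\}}$.

By Lemma~\ref{lem:triangle}, the image of each triangle has a common wall. Triangles with two members in common give the same wall.

For fixed $y$, the groups $\theta L(y,t)$ have a unique common wall $M_y'$. If $|N(s)|\geq3$ this follows from (T1). If $N(s)=\{t,t'\}$, then Lemma~\ref{lem:ample}(c) gives $u\in s^\perp$ not commuting with $t'$. By Lemma~\ref{lem:ample}(b), $u$ commutes with $t$, and (T2) applies.

Clearly $M'_{ys}=M'_y$. Given $u\in s^\perp$, choose $t\in N(s)$ commuting with $u$, and choose another $t'\in N(s)$. If $t'$ also commutes with $u$, then the families at $y$ and $yu$ have two members in common. If not, the triangle (T2) has two members in each family. In both cases $M'_{yu}=M'_y$. The carrier is connected, so $\theta M:=M'_y$ is independent of $y$.

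The same construction applies to $\theta^{-1}$. A wall is determined by any two members of $\cP_2$ that contain it, so the two maps on walls are mutually inverse.

Finally, suppose $M$ and $H$ cross in a square at $y$ and have types $s$ and $u$. Choose a connected triple $A\ni s$ with $u\in A^\perp$, and let $P:=yW_Ay^{-1}$. Since $A$ and $A^\perp$ are irreducible with at least three elements, there are $L,\bar L\in\cP_2$ with $M\in L\leq P$ and $H\in\bar L\leq P^\perp$. Then $\theta M\in\theta P$ and $\theta H\in(\theta P)^\perp$, so these walls cross. The converse is symmetric.
\end{proof}

\subsection{Recognizing halfspaces}\label{sec:halfspaces}
The \emph{crossing graph} has a vertex for each wall and an edge for each pair of walls that cross.

\begin{lemma}\label{lem:sides}
Let $(W,S)$ be ample and let $M$ be a wall. Deleting $M$ and the walls that cross it from the crossing graph leaves exactly two components. They consist of the walls on the two sides of $M$.
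\end{lemma}
\begin{proof}
Walls on opposite sides of $M$ do not cross. So it suffices to show that the walls on the side $M^+$ span a nonempty connected subgraph.

Let $s$ be the type of $M$. For a vertex $y\in M^+$, let $G_y$ be the set of walls dual to the edges at $y$ with labels in $N(s)$. None of them crosses $M$, and $G_y$ is nonempty and connected by Lemma~\ref{lem:ample}(d). Let $H$ be the wall dual to an edge of $M^+$ from $y$ to $yu$. We show that $G_y$ and $G_{yu}$ lie in one component, which contains $H$ unless $H$ crosses $M$. Since $M^+$ is connected, this proves the lemma.

If $u\in N(s)$, then $H\in G_y\cap G_{yu}$.

If $u\in s^\perp$, choose $t\in N(s)$ commuting with $u$. The wall of type $t$ at $y$ belongs to $G_y\cap G_{yu}$ and crosses $H$.

If $u=s$, then the carriers of $H$ and $M$ are spanned by distinct cosets of $W_{\{s\}\cup s^\perp}$. A shortest path from the first carrier to the second begins by crossing a wall $H_1$ that separates them and has type $t\in N(s)$. By Lemma~\ref{lem:ample}(c), choose a neighbor $v\in s^\perp$ of $t$. The wall $H_2$ of type $v$ at $y$ crosses $H$ but not $H_1$, so it does not cross $M$. It is dual to edges at both $y$ and $ys$. By Lemma~\ref{lem:ample}(b), some element of $N(s)$ commutes with $v$, so $H_2$ crosses a wall of $G_y$ and a wall of $G_{ys}$.
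\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ivanov}]
By Proposition~\ref{prop:walls} and Lemma~\ref{lem:sides}, $\theta$ induces a bijection on halfspaces that respects complements. It also respects inclusions. Indeed, a halfspace of $M$ is strictly contained in a halfspace of $H$ exactly when $M$ and $H$ are disjoint, $M$ is on the given side of $H$, and $H$ is not on the given side of $M$. A finite dimensional CAT(0) cube complex is determined by its poset of halfspaces \cite{Sag}. So there is an isomorphism $\Theta\colon\Sigma\to\Sigma'$ inducing $\theta$ on walls.

At each vertex $x$, the map $\Theta$ gives a bijection of edge labels. It preserves squares, so it is an isomorphism $\alpha_x\colon\Gamma\to\Gamma'$. Opposite edges of a square have the same label, so $\alpha_x$ and $\alpha_{xs}$ agree on $\{s\}\cup s^\perp$. By Lemma~\ref{lem:ample}(f) they are equal. Hence $\alpha_x$ is independent of $x$, and $\Theta$ is a standard map.

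Each member of $\cP_2$ is determined by two of its walls, and each member of $\cP_3$ by two members of $\cP_2$ that it contains. So $\Theta$ induces $\theta$.

For uniqueness, Lemma~\ref{lem:ample}(e) shows that a vertex $x$ is the only vertex common to the regions $R_P$, $P\in\cP_3$, that contain it. A standard map $W\to W$ that preserves each $P\in\cP_3$ therefore fixes every vertex.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

Section~\ref{sec:ampleqi} proves the rigidity theorems, and Section~\ref{sec:random} shows that they apply to random diagrams.

\subsection{Quasiisometries of ample systems}\label{sec:ampleqi}

\begin{theorem}\label{thm:main}
Let $(W,S)$ and $(W',S')$ be ample. For all $\lambda$ and $\epsilon$ there exists $D'$ such that every $(\lambda,\epsilon)$-quasiisometry $f\colon W\to W'$ is within distance $D'$ of a standard map. No other standard map is at bounded distance from $f$.
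\end{theorem}

Let $\bar f$ be a quasiinverse of $f$. Write $f(P)\prec P'$ if the image of a parabolic subcomplex with stabilizer $P$ is carried by $P'$. By Lemma~\ref{lem:carry}, this does not depend on the subcomplex. The same lemma shows that if $P$ is irreducible and infinite, then
\begin{equation}\label{eq:compose}
f(P)\prec P'\ \text{ and }\ \bar f(P')\prec P''\quad\Longrightarrow\quad P\leq P''.
\end{equation}
Write $f(P)\approx P'$ if $f(P)\prec P'$ and $\bar f(P')\prec P$. This means that $f$ matches the corresponding subcomplexes up to finite Hausdorff distance. There is at most one infinite irreducible $P'$ with this property.

\begin{proposition}\label{prop:theta}
The quasiisometry $f$ determines bijections $\theta$ as in Theorem~\ref{thm:ivanov}, with $f(P)\approx\theta P$ for all $P\in\cP_2\cup\cP_3$. There is a constant $D$, depending only on $\lambda$, $\epsilon$, and the two systems, such that $f(R_P)\subset\nbhd_D(R_{\theta P})$ for all $P\in\cP_3$.
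\end{proposition}
\begin{proof}
Let $P\in\cP_3$ have type $A$. By ampleness, Theorem~\ref{thm:product} applies to $A$ and $B=A^\perp$. It gives $Q'\leq P'^\perp$ with
\[f(P)\prec P',\qquad f(P^\perp)\prec Q',\qquad f(R_P)\subset\nbhd_D(R_{P'}).\]
Since $P$ has exponential growth, so does $P'$. Hence $P'$ contains some $P_0\in\cP_3'$, and $Q'\leq P_0^\perp$. Applying Theorem~\ref{thm:product} to $\bar f$ and $P_0$ gives $Q''\leq P''^\perp$ with
\[\bar f(P_0)\prec P'',\qquad\bar f(P_0^\perp)\prec Q''.\]

By \eqref{eq:compose}, $P^\perp\leq Q''$. Therefore $P''\leq Q''^\perp\leq(P^\perp)^\perp=P$. Now $P''$ has exponential growth and no proper parabolic subgroup of $P$ does, so $P''=P$. It follows that $Q''=P^\perp$.

Applying \eqref{eq:compose} in the other direction gives $P_0^\perp\leq Q'$. Hence $Q'=P_0^\perp$ and $P'\leq(P_0^\perp)^\perp=P_0$. Setting $\theta P:=P'=P_0$, we have shown that
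\begin{equation}\label{eq:match}
f(P)\approx\theta P\qquad\text{and}\qquad f(P^\perp)\approx(\theta P)^\perp.
\end{equation}
The same construction for $\bar f$ gives the inverse map, so $\theta\colon\cP_3\to\cP_3'$ is a bijection.

Let $L\in\cP_2$. By Lemma~\ref{lem:ample}(a), $L$ lies in distinct $P_1,P_2\in\cP_3$. By Lemma~\ref{lem:carry}(2), $f(L)\prec\theta L:=\theta P_1\cap\theta P_2$. This parabolic is infinite and has rank at most two, so it belongs to $\cP_2'$. A quasiisometric embedding of a line into a line is coarsely onto, so $f(L)\approx\theta L$. Again $\bar f$ gives the inverse map.

By Lemma~\ref{lem:carry}, the relations $L\leq P$ and $L\leq P^\perp$ are equivalent to containment of the corresponding subcomplexes in finite neighborhoods of one another, in the indicated direction. By \eqref{eq:match}, $\theta$ and its inverse preserve both relations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
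Let $\Theta$ be the standard map that induces the bijections $\theta$ of Proposition~\ref{prop:theta}. Fix $x\in W$ and $s\in S'$. By Lemma~\ref{lem:ample}(e), there is $P\in\cP_3$ with $x\in R_P$ such that no wall of type $s$ cuts $R_{\theta P}=\Theta(R_P)$.

The region $R_{\theta P}$ contains $\Theta(x)$ and is within distance $D$ of $f(x)$. Every wall of type $s$ that separates $f(x)$ from $\Theta(x)$ separates $f(x)$ from this region, so there are at most $D$ such walls. Summing over $s$ gives
\[d(f(x),\Theta(x))\leq|S'|\,D=:D'.\]
Any standard map at bounded distance from $f$ induces $\theta$, so it equals $\Theta$.
\end{proof}

\begin{corollary}\label{cor:groups}
Let $(W,S)$ be ample, and let $\widehat W:=W\rtimes\Aut(\Gamma)$.
\begin{enumerate}
\item Every finitely generated group $G$ quasiisometric to $W$ has a homomorphism to $\widehat W$ with finite kernel and finite index image.
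\item Every isomorphism between finite index subgroups of $W$ is conjugation by an element of $\widehat W$.
\end{enumerate}
\end{corollary}
\begin{proof}
The group $\widehat W$ is the group of standard maps $W\to W$. It acts transitively on $W$ with finite stabilizers.

For (1), let $q\colon G\to W$ be a quasiisometry with quasiinverse $\bar q$. The maps $x\mapsto q(g\,\bar q(x))$, for $g\in G$, are quasiisometries with uniform constants. Each is therefore uniformly close to a unique $\Theta_g\in\widehat W$. By uniqueness, $g\mapsto\Theta_g$ is a homomorphism. The map $g\mapsto\Theta_g(1)$ is at bounded distance from $g\mapsto q(g\,\bar q(1))$, so it is a quasiisometry. Hence the kernel is finite and the image has finite index.

For (2), an isomorphism $\psi$ between finite index subgroups extends to a quasiisometry of $W$, which is close to some $\Theta\in\widehat W$. For $h$ in the domain of $\psi$, the standard maps $\psi(h)$ and $\Theta h\Theta^{-1}$ are at bounded distance from each other, so they are equal.
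\end{proof}

\subsection{Random diagrams}\label{sec:random}

\begin{theorem}\label{thm:random}
Let each pair of elements of an $n$-element set $S$ commute with probability $p=p(n)$, independently. If $np^3(1-p)\geq40\log n$, then the resulting right-angled system is ample with probability tending to $1$ as $n\to\infty$.
\end{theorem}
\begin{proof}
Assume $n\geq30$, and fix any three-element set $A\subset S$. The number $k:=|A^\perp|$ is binomially distributed, with mean $\mu=(n-3)p^3$, and $\mu(1-p)\geq36\log n$. By Chernoff's inequality, the probability that $k\leq\mu/2$ is at most $e^{-\mu/8}\leq n^{-9/2}$.

Condition on the set $A^\perp$, and suppose $k>\mu/2$. Then $k\geq3$ and
\[p^{k/2}\leq e^{-(1-p)k/2}\leq n^{-9}.\]
The pairs disjoint from $A$ are still independent. The probability that $A^\perp$ is not irreducible is at most
\[\sum_{1\leq j\leq k/2}\binom kj\,p^{j(k-j)}\leq\sum_{j\geq1}\bigl(n\,p^{k/2}\bigr)^j\leq2n^{-8}.\]
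The probability that some vertex outside $A\cup A^\perp$ has no neighbor in $A^\perp$ is at most $np^k\leq n^{-17}$.

There are fewer than $n^3$ sets $A$. So with probability tending to $1$, every three-element set $A$ has $A^\perp$ irreducible of size at least three, and $(A^\perp)^\perp=A$. In that event $\Gamma\smallsetminus A$ is connected for every such $A$, so $\Gamma$ is connected.
\end{proof}

\begin{corollary}\label{cor:count}
For a proportion tending to $1$ of the diagrams on $n$ labelled vertices, every quasiisometry of the right-angled Coxeter group $W$ is at bounded distance from a unique left translation. The number of quasiisometry classes of right-angled Coxeter groups of rank $n$ is $(1+o(1))\,2^{\binom n2}/n!$.
\end{corollary}
\begin{proof}
Take $p=1/2$. Almost every diagram is ample, by Theorem~\ref{thm:random}, and has no nontrivial automorphism \cite{ER}. Theorem~\ref{thm:main} gives the first statement.

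The ample diagrams form at least $(1-o(1))\,2^{\binom n2}/n!$ isomorphism classes, and by Theorem~\ref{thm:main} these define pairwise nonquasiisometric groups. The total number of isomorphism classes of graphs on $n$ vertices is $(1+o(1))\,2^{\binom n2}/n!$ \cite[Chapter~9]{HarPal}.
\end{proof}

\section*{AI use}
The arguments and text of this article were produced by an AI system.

\end{document}
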